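\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}

\title{\bf Regularity of free convolution for \boldmath{$k$}-tuples:
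atoms, ideals and selflessness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cD_c(k)$ be the space of joint distributions of $k$ selfadjoint
elements in a $C^*$-probability space. Let $\lambda$ be a free convolution
$\mu\boxplus\nu$, or a convolution power $\mu^{\boxplus t}$ with $t>1$,
where $\mu,\nu\in\cD_c(k)$ are tracial. Outside three degenerate situations,
we prove that the $C^*$-algebra of $\lambda$ has a simple ideal of finite
codimension, and that the von Neumann algebra of $\lambda$ is the direct sum
of a II$_1$ factor and a finite dimensional algebra. We give exact criteria
for simplicity and for factoriality, in terms of the matricial atoms of
$\mu$ and $\nu$. These are multi-variable counterparts of the regularity
theorems for $\boxplus$ on the real line.

We then prove that whenever the $C^*$-algebra is simple it is selfless, and
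therefore has a unique trace, stable rank one and strict comparison. For
$k\geq2$ this applies at every positive time to the free Brownian motion
started at any tracial distribution. We also obtain consequences for
$\boxplus$-infinitely divisible distributions and for the transformations
$\bB_t$ of Belinschi and Nica.
\end{abstract}

\section{Introduction}

{\bf 1.1 Review of past work.}
On the real line, free convolution has a strong regularizing effect. If
$\mu,\nu$ are not point masses, then $\mu\boxplus\nu$ is the sum of an
absolutely continuous measure and finitely many atoms. An atom occurs exactly
when $\mu(\{a\})+\nu(\{b\})>1$ for some $a,b$ \cite{BV98,Be08}. The same is
true of $\mu^{\boxplus t}$ for $t>1$, with the condition
$\mu(\{a\})+1/t>1$ \cite{BB04}.

Belinschi and Nica \cite{BN08} used the convolution powers to define the
semigroup
\[
\bB_t(\mu)=\bigl(\mu^{\boxplus(1+t)}\bigr)^{\uplus 1/(1+t)},\qquad t\geq0,
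\]
where $\uplus$ is Boolean convolution. In \cite{BN09} they carried this
semigroup over to $\cD_c(k)$, together with its relations to
$\boxplus$-infinite divisibility and to the free Brownian motion
$\nu\boxplus\gamma_t$. Here $\gamma_t$ is the distribution of $k$ free
semicircular elements of variance $t$. The results of \cite{BN09} are
algebraic identities, and they do not address regularity.

A distribution $\mu\in\cD_c(k)$ has no density. Its support and its measure
class are replaced by the algebras $C^*(\mu)$ and $W^*(\mu)$ generated in
the GNS representation. The regularity problem is thus to describe these
algebras for a free convolution.

Several special cases are understood. When $\mu$ and $\nu$ live on
complementary sets of coordinates, the algebras of $\mu\boxplus\nu$ are free
products. For these see \cite{Av82,Dy99,Iv06} on simplicity, \cite{Ue11} on
factoriality, and \cite{HKR25,FKOP25} on selflessness. For tracial $\nu$ and
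$k\geq2$, the algebra $W^*(\nu\boxplus\gamma_t)$ is a factor by Dabrowski's
theorem \cite{Da10}. Free Gibbs laws close to $\gamma_1$ generate the same
$C^*$-algebra as $\gamma_1$ \cite{GS14}. Amrutam, Jekel and Wasilewski
\cite{AJW26} derive simplicity from rapid decay and spectral gap. The atoms
of linear pencils in sums of free tuples are described in \cite{BBL19}.
These results do not decide whether $C^*(\mu\boxplus\nu)$ is simple in
general, even for $\nu=\gamma_t$.

\medskip

{\bf 1.2 Description of results of this paper.}
Let $\mu\in\cD_c(k)$ be tracial. A {\em matricial atom} of $\mu$ is a
direct summand $M_n(\bC)$ of $W^*(\mu)$. Its {\em weight} $w$ is the trace
of the unit of this summand. We put
\[
\alpha(\mu):=\max\{w/n^2\},
\]
the maximum being taken over all matricial atoms, and $\alpha(\mu)=0$ if
there are none. For $k=1$ this is the mass of the largest atom.

Let $X_1,\dots,X_k$ be the generators of $C^*(\mu)$. We say that $\mu$ is
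{\em supported on a line} if $\dim\spn\{1,X_1,\dots,X_k\}\leq2$. We call
$\mu$ a {\em point mass} if $\dim C^*(\mu)=1$, and {\em two-point} if
$\dim C^*(\mu)=2$. We consider two cases, a sum and a power:
\begin{itemize}
\item[(S)] $\lambda=\mu\boxplus\nu$ and $\alpha=\alpha(\mu)+\alpha(\nu)$,
where $\mu,\nu\in\cD_c(k)$ are tracial, neither is a point mass, and they
are not both two-point.
\item[(P)] $\lambda=\mu^{\boxplus t}$ and $\alpha=\alpha(\mu)+1/t$, where
$\mu\in\cD_c(k)$ is tracial and $t>1$.
\end{itemize}

A unital $C^*$-algebra $A\neq\bC$ with a faithful trace $\tau$ is
{\em selfless} \cite{Ro25} if the diagonal embedding of $A$ in a norm
ultrapower extends to a trace-preserving embedding of the reduced free
product $(A,\tau)*(A,\tau)$. Such an algebra is simple, has stable rank one
and strict comparison, and $\tau$ is its only tracial state
\cite[Theorem 3.1]{Ro25}.

\begin{theorem}\label{thm:main}
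In each of the cases {\rm(S)} and {\rm(P)}, suppose that $\lambda$ is not
supported on a line.

$1^o$ $C^*(\lambda)$ has a simple closed ideal of finite codimension.
$W^*(\lambda)$ is the direct sum of a {\rm II}$_1$ factor and a finite
dimensional algebra, possibly zero.

$2^o$ $W^*(\lambda)$ is a factor if and only if $\alpha\leq1$.
$C^*(\lambda)$ is simple if and only if $\alpha<1$.

$3^o$ If $\alpha<1$, then $C^*(\lambda)$ is selfless.
\end{theorem}

The exclusions are necessary. Convolution with a point mass is a
translation. A distribution supported on a line generates a commutative
algebra. Two two-point distributions give a subalgebra of the algebra of
two projections.

\begin{corollary}\label{cor:main}
Let $k\geq2$.

$1^o$ $C^*(\nu\boxplus\gamma_t)$ is selfless for every tracial
$\nu\in\cD_c(k)$ and every $t>0$.

$2^o$ Let $\lambda\in\cD_c(k)$ be tracial, $\boxplus$-infinitely divisible,
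and not supported on a line. Then either $C^*(\lambda)$ is selfless, or it
has exactly one character, and the kernel of this character is simple.

$3^o$ Let $\mu\in\cD_c(k)$ be tracial and not supported on a line, and let
$t>\alpha(\mu)/(1-\alpha(\mu))$. Then the quotient of $C^*(\bB_t(\mu))$ by
the compact operators it contains is isomorphic to the selfless algebra
$C^*(\mu^{\boxplus(1+t)})$.
\end{corollary}

{\bf 1.3 Further remarks.}
Proofs of simplicity for free products average over unitaries taken from the
free factors. Here such unitaries are not available, since
$C^*(\mu\boxplus\nu)$ need not contain either of the two tuples being added.
We work instead with the unitary group $e^{\ii sZ}$ of one linear
combination $Z$ of the generators. We make no assumption of smallness, rapid
decay or finite Fisher information. Traciality is used, and we do not treat
non-tracial $\mu$ and $\nu$.

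The proof borrows several ideas. The factorization of the resolvent in
Lemma \ref{lem:fact} is a variant of Haagerup's computation of the
$R$-transform \cite{Ha97}. Section 4 is modelled on Kato's theory of smooth
operators \cite{Ka66}. The averaging arguments descend from those of Powers,
as developed in \cite{Av82,Dy99}. The passage from an isometry to
selflessness is due to Ozawa \cite{Oz25}.

The paper is organized as follows. Section 2 sets up a framework common to
(S) and (P). Section 3 studies eigenvectors of $Z$ in arbitrary
representations, and Section 4 studies the group $e^{\ii sZ}$. Parts $1^o$
and $2^o$ of Theorem \ref{thm:main} are proved in Section 5, and part $3^o$
in Section 6. Section 7 contains the proof of Corollary \ref{cor:main}.

\section{Framework, and review of subordination}

From here to the end of Section 6, the hypotheses of Theorem \ref{thm:main}
are in force. For $i\in\{1,2\}$ we write $i'=3-i$.

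\begin{notation}\label{not:frame}
$1^o$ Let $B_1=C^*(\mu)$, with generators $X_j$. In case (S), let
$B_2=C^*(\nu)$, with generators $X_j'$, and put $q=1$. In case (P), let
$B_2=\bC q+\bC(1-q)$ for a projection $q$ of trace $1/t$, and put $X_j'=0$.
We also write $q_1=1$ and $q_2=q$.

Let $(D,\tau)$ be the reduced free product of $B_1$ and $B_2$. It acts on
$H=L^2(D,\tau)$ with cyclic vector $\Omega$, and we put $M=D''$.

$2^o$ Let $\cV$ be the real span of the pairs $(X_j,X_j')$. Let
$A\subseteq qDq$ be the $C^*$-algebra generated by $q$ and the elements
$q(a_1+a_2)q$ with $(a_1,a_2)\in\cV$. Then $A\cong C^*(\lambda)$, and the
weak closure of $A$ is $W^*(\lambda)$. In case (P) this is the description
of convolution powers by free compression \cite{NS96}.

$3^o$ We fix $(a_1,a_2),(b_1,b_2)\in\cV$ such that
\begin{equation}\label{eq:nondeg}
1,a_1,b_1\ \text{are linearly independent, and in case (S) also }
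a_2\notin\bC1.
\end{equation}
After possibly exchanging $\mu$ and $\nu$, this can be done unless we are in
case (S) with both distributions supported on lines. These lines are then
not parallel, so $A=D$, and one of the $B_i$ has dimension at least $3$. In
that situation we replace $\cV$ by the space of all pairs of selfadjoint
elements. This does not change $A$, and it makes (\ref{eq:nondeg}) possible.

$4^o$ We put
\[
Z=q(a_1+a_2)q,\qquad W=q(b_1+b_2)q .
\]
Functions of $Z$ are computed in $qMq$. This applies in particular to
$R(z)=(z-Z)^{-1}$ and $u_s=e^{\ii sZ}$.

$5^o$ For real $x$ let $m_i(x)=\tau(q_i1_{\{x\}}(a_i))$, and put
\[
\Sigma=\{x_1+x_2\mid m_1(x_1)+m_2(x_2)\geq1\}.
\]
This set is finite, because $\max m_i<1$ for both $i$.
\end{notation}

\begin{definition}\label{def:adm}
Let $F_i(\omega)=1/\tau(q_i(\omega-a_i)^{-1})$ and
$h_i(\omega)=F_i(\omega)-\omega$. A triple $(z,\omega_1,\omega_2)$ with
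$\im z\geq0$ and $\beta_i:=\im\omega_i>0$ is {\em admissible} if
\begin{equation}\label{eq:sub}
F_1(\omega_1)=F_2(\omega_2)=\omega_1+\omega_2-z=:F .
\end{equation}
Equivalently, $\omega_{i'}=z+h_i(\omega_i)$ for both $i$. For such a triple
we put
\[
\rho_i=Fq_i(\omega_i-a_i)^{-1},\qquad r_i=\rho_i-1 .
\]
Then $\tau(r_i)=0$ and $r_i\neq0$. Also $\|\rho_i\|_2^2=\im F/\beta_i$, and
a direct calculation gives
\begin{equation}\label{eq:norms}
\|r_i\|_2^2=\frac{\beta_{i'}-\im z}{\beta_i},\qquad
h_i'(\omega_i)=\tau(r_i^2).
\end{equation}
So $\|r_1\|_2\|r_2\|_2\leq1$, with strict inequality when $\im z>0$.

An open interval is {\em regular} for $(a_1,a_2)$ if (\ref{eq:sub}) has a
solution $\omega_1(z),\omega_2(z)\in\bC^+$ which is analytic on a complex
neighbourhood of the interval.
\end{definition}

\begin{remark}\label{rem:known}
(Review of one-variable results.) We use two known facts. First, there are
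analytic {\em subordination functions} $\omega_1,\omega_2:\bC^+\to\bC^+$
which solve (\ref{eq:sub}) with $F=1/\tau(R(z))$. Second, the distribution
of $Z$ has a nonzero absolutely continuous part. In case (S), see
\cite{BB07} and \cite[Theorem 4.1]{Be08}. In case (P), see \cite{BB04}.
There $F_2(\omega)=t\omega$, and $\omega_1(z)$ is the value at $tz$ of the
subordination function for the $t$-th convolution power of the law of $a_1$.
\end{remark}

\begin{lemma}\label{lem:x0}
There is a real point $x_0\notin\Sigma$ across which the subordination
functions continue analytically, with $\omega_i(x_0)\in\bC^+$ and
$\tau(r_1^2)\tau(r_2^2)\neq1$ at $x_0$. Some fixed interval around $x_0$ is
regular for all pairs sufficiently close in norm to $(a_1,a_2)$.
\end{lemma}

\noindent{\bf Proof.}
By Remark \ref{rem:known}, there is a set of positive Lebesgue measure on
which $\omega_1,\omega_2$ have finite boundary values and $\im F>0$. At such
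a point one $\omega_i$ lies in $\bC^+$. So does the other, since
$\omega_{i'}=x+h_i(\omega_i)$ and $\im h_i>0$ on $\bC^+$.

The analytic function $1-h_1'(\omega_1)h_2'(\omega_2)$ is bounded by
(\ref{eq:norms}), and it tends to $1$ as $z\to\ii\infty$. Hence its boundary
values are nonzero almost everywhere. This function is the Jacobian
determinant of the system $\omega_{i'}-z-h_i(\omega_i)=0$. Choose
$x_0\notin\Sigma$ with all these properties, and apply the implicit function
theorem with $(a_1,a_2)$ as a parameter.
\hfill$\square$

\begin{notation}\label{not:J}
We fix a small regular interval $J\ni x_0$ whose closure misses $\Sigma$.
On $J$ the distribution of $Z$ has a continuous positive density. We take
$J$ so small that, for $z,z'$ close to $J$,
\begin{equation}\label{eq:J}
1+\tau\bigl(r_1(z')^*r_1(z)\bigr)\neq0,\qquad
\tau\bigl(r_1(z')r_1(z)\bigr)\,\tau\bigl(r_2(z')r_2(z)\bigr)\neq1 .
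\end{equation}
\end{notation}

\begin{definition}\label{def:model}
Let $p_2\in B(H)$ be the projection onto the span of the reduced words whose
first letter is in $B_1$, and let $p_1=1-p_2$. Then
\begin{equation}\label{eq:model}
p_1+p_2=1,\qquad p_ibp_i=\tau(b)p_i\quad(b\in B_i).
\end{equation}
Let $\cT=C^*(D,p_1)$. A {\em model} is a unital representation of $\cT$ on a
Hilbert space $\cK$. Every representation of a $C^*$-subalgebra of $\cT$ is
contained in the restriction of a model.

In a model, (\ref{eq:model}) gives isometries
\[
\iota_i:L^2(B_i)\otimes p_i\cK\to\cK,\qquad b\otimes\xi\mapsto b\xi .
\]
Both $\iota_i$ and $\iota_i^*$ intertwine the actions of $B_i$. For
$\xi\in\cK$ we have
$p_i\xi=(\langle\,\cdot\,,1\rangle\otimes\mathrm{id})\iota_i^*\xi$.
\end{definition}

\section{A factorization, and the eigenvectors of \boldmath{$Z$}}

\begin{notation}
Put $\tilde a_1=a_1q$ and $\tilde a_2=Z-a_1q$. For an admissible triple,
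define the following elements of $\cT$:
\[
V_+=\sum_i r_ip_i,\qquad
N_+=\sum_i p_{i'}(\omega_iq-\tilde a_i),\qquad
\cG=F^{-1}\sum_i(\rho_i-\rho_ip_i\rho_i).
\]
We obtain $V_-$ and $N_-$ by replacing $\omega_i,r_i$ with
$\bar\omega_i,r_i^*$. Each identity below has a conjugate version, in which
the signs are exchanged and $z,\cG$ become $\bar z,\cG^*$.

By (\ref{eq:model}), $r_ip_i$ maps into the range of $p_{i'}$ and has norm
$\|r_i\|_2$. Therefore
\begin{equation}\label{eq:corner}
p_{i'}(1-V_+)=1-\rho_ip_i,\qquad (1-V_-^*)p_{i'}=1-p_i\rho_i .
\end{equation}
Moreover $\|V_\pm^2\|\leq\|r_1\|_2\|r_2\|_2$, so $1-V_\pm$ is invertible
when $\im z>0$.
\end{notation}

\begin{lemma}\label{lem:fact}
For every admissible triple the following hold.

$1^o$ $(1-V_-^*)N_+=zq-Z$.

$2^o$ If $\im z>0$, then $(1-V_+)R(z)(1-V_-^*)=\cG$.

$3^o$ The elements $1-q$, $(1-V_+)q$, $zq-Z$ and $N_+$ are left multiples of
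$1-V_+$, with coefficients depending smoothly on the triple.
\end{lemma}

\noindent{\bf Proof.}
Since $q\tilde a_2=a_2$, we have $\rho_i(\omega_iq-\tilde a_i)=Fq$ for both
$i$. So (\ref{eq:corner}) gives
\[
(1-V_-^*)N_+=\sum_i(\omega_iq-\tilde a_i-Fp_iq)=zq-Z .
\]

The $i$-th term of $\cG$ equals
$F^{-1}(1-\rho_ip_i)\rho_i=F^{-1}\rho_i(1-p_i\rho_i)$, so it is supported on
$p_{i'}$ on both sides. Hence $\cG N_+=(1-V_+)q$. Together with $1^o$ this
gives
\[
(1-V_+)R(z)=\cG(1-V_-^*)^{-1}q .
\]
The last factor $q$ can be dropped. Indeed, $\rho_2(1-q)=0$ implies that
$1-q=(1-V_-^*)p_1(1-q)$ and $\cG p_1(1-q)=0$. This proves $2^o$.

By (\ref{eq:corner}), the left ideal generated by $1-V_+$ contains
\[
1-q=(1-q)(1-\rho_2p_2),\quad
\Delta_1=(\omega_1-a_1)(1-\rho_1p_1),\quad
\Delta_2=(\omega_2q-a_2)(1-\rho_2p_2).
\]
As it contains $1-q$, it is invariant under right multiplication by $q$.
Part $3^o$ now follows from
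\[
zq-Z=(q\Delta_1+\Delta_2)q,\qquad
N_+=p_2\Delta_1q+p_1(zq-Z-\Delta_1q).\eqno\square
\]

\begin{notation}\label{not:Pi}
For an admissible triple with $z$ real, put
\[
Q=\beta_1p_2+\beta_2p_1,\qquad \Pi_\pm=\mp(2\ii Q)^{-1}N_\mp .
\]
Then $\Pi_++\Pi_-=q$. By (\ref{eq:norms}) we also have $V_\pm^*QV_\pm=Q$.
\end{notation}

\begin{notation}\label{not:S}
Let $\cK$ be a model, and let $v\in q\cK$ be a unit vector with $Zv=xv$. Put
\[
S=\spn\{v,a_1v\},\qquad S_i=p_iS,\qquad\widehat S=S_1\oplus S_2,
\]
\[
\cN_i=\{\xi\in\cK\mid\iota_i^*\xi\in L^2(B_i)\otimes S_i\}.
\]
The closed subspace $\cN_i$ is $B_i$-invariant. It contains $S_i$ and
satisfies $p_i\cN_i=S_i$, so it is also invariant under $p_1$ and $p_2$.
\end{notation}

\begin{lemma}\label{lem:eig}
$1^o$ If $\dim S=1$, then $v$ is an eigenvector of $a_1$ and of $a_2$, and
$x\in\Sigma$.

$2^o$ If $\dim S=2$, then $\widehat S\subseteq\cN_1\cap\cN_2$. Moreover,
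there is $\xi\in S_1$ such that the vector
$\phi=(\mathrm{id}\otimes\langle\,\cdot\,,\xi\rangle)\iota_1^*v$ of
$L^2(B_1)$ has the form $(c+c'a_1)^{-1}$, with $c,c'\in\bC$.
\end{lemma}

\noindent{\bf Proof.}
$1^o$ If $a_1v=x_1v$, then $a_2v=q\tilde a_2v=x_2v$ with $x_2=x-x_1$. The
projection $q_i1_{\{x_i\}}(a_i)$ fixes $\iota_i^*v$, so
$\|p_iv\|^2\leq m_i(x_i)$. Adding these two inequalities gives $x\in\Sigma$.

\smallskip

$2^o$ It suffices, for the first assertion, to show that
$S\subseteq\cN_1\cap\cN_2$. Note that $v,\tilde a_iv$ is a basis of $S$ for
each $i$. We distinguish two cases.

{\em Case 1: $\dim S_1=\dim S_2=1$.} Then $S=\widehat S$. Write
$S_i=\bC\xi_i$ and $\xi_i=(c_i+c_i'\tilde a_i)v$. Applying $q_i$ and then
$\iota_i^*$, we get
\[
(c_iq_i+c_i'a_i)\,\iota_i^*v=q_i\otimes\xi_i .
\]
The kernel projection of the normal element $c_iq_i+c_i'a_i$ of
$q_iB_i''q_i$ annihilates the left-hand side. So it annihilates $q_i$, and
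hence it is zero. It follows that $\iota_i^*v\in L^2(B_i)\otimes\xi_i$. In
particular $v\in\cN_i$ and
$\iota_1^*v=(c_1+c_1'a_1)^{-1}\otimes\xi_1$.

By $B_i$-invariance we get $S\subseteq\cN_1$, and in case (S) also
$S\subseteq\cN_2$. In case (P) we have $p_2qp_2=t^{-1}p_2$, so $v$ is not a
multiple of $\xi_2$. Then $S=\spn\{v,\xi_2\}\subseteq\cN_2$.

{\em Case 2: $\dim S_{i'}=2$ for some $i$.} We first produce an admissible
triple with $z=x$. Take the triple given by the subordination functions at
$z=x+\ii\eps$, and let $\beta=\min(\beta_1,\beta_2)$. By (\ref{eq:norms}),
\[
1-\|r_1\|_2\|r_2\|_2\geq\eps/2\beta .
\]
The vector $\zeta=N_+v$ satisfies $\zeta=\ii\eps v+V_-^*\zeta$, by Lemma
\ref{lem:fact}. Thus $\|p_j\zeta\|\leq\eps+\|r_j\|_2\|p_{j'}\zeta\|$ for
$j=1,2$, and so
\[
\|p_{i'}\zeta\|\leq
\frac{\eps(1+\|r_{i'}\|_2)}{1-\|r_1\|_2\|r_2\|_2}
\leq2\beta\Bigl(1+\sqrt{\beta_i/\beta_{i'}}\Bigr)
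\leq4\sqrt{\beta\beta_i}.
\]
On the other hand $p_{i'}\zeta=\omega_ip_{i'}v-p_{i'}\tilde a_iv$ is a
combination of two fixed, linearly independent vectors. So there is
$\delta>0$, independent of $\eps$, with
\[
\|p_{i'}\zeta\|^2\geq\delta(1+|\omega_i|^2)\geq\delta\beta_i .
\]
Therefore $\beta\geq\delta/16$. The function $h_1$ is bounded on
$\{\im\omega\geq\delta/16\}$. So $\omega_2=z+h_1(\omega_1)$ stays in a
compact subset of $\bC^+$ as $\eps\to0$, and then so does
$\omega_1=z+h_2(\omega_2)$. A limit point gives an admissible triple with
$z=x$.

For this triple put $v_\pm=\Pi_\pm v$. Then $v_\pm\in\widehat S$ and
$v=v_++v_-$. Lemma \ref{lem:fact}$.1^o$ gives $V_\pm^*Qv_\pm=Qv_\pm$.
Combined with $V_\pm^*QV_\pm=Q$, this yields
$\|Q^{1/2}(1-V_\pm)v_\pm\|=0$. Write $\rho_j^+=\rho_j$ and
$\rho_j^-=\rho_j^*$. By (\ref{eq:corner}),
\begin{equation}\label{eq:wave}
v_\pm=\rho_j^\pm p_jv_\pm,\qquad
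\iota_j^*p_{j'}v_\pm=(\rho_j^\pm-1)\otimes p_jv_\pm\qquad(j=1,2).
\end{equation}
In particular $a_1v_\pm\in\spn\{v_\pm,p_1v_\pm\}$. So
$S_j=\spn\{p_jv_+,p_jv_-\}$, and (\ref{eq:wave}) shows that
$\widehat S\subseteq\cN_1\cap\cN_2$.

The vectors $p_{i'}v_\pm$ are linearly independent. Since $r_{i'}\neq0$,
(\ref{eq:wave}) shows that the $p_iv_\pm$ are independent too. Finally
\[
\iota_1^*v=\rho_1\otimes p_1v_++\rho_1^*\otimes p_1v_-,
\]
so a suitable $\xi$ gives $\phi=\rho_1$.
\hfill$\square$

\medskip

The next proposition is where the second element $W$ enters.

\begin{proposition}\label{prop:spread}
Suppose that $\dim S=2$. Then the spectral measure of $Z$ at the vector $Wv$
charges every open subinterval of every regular interval.
\end{proposition}

\noindent{\bf Proof.}
By Lemma \ref{lem:eig}, the space $\cN=\cN_1+\cN_2$ equals
$p_2\cN_1\oplus p_1\cN_2$. It is closed and contains $(b_1+b_2)v$. It is
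invariant under $\cG$ and $\cG^*$, and
$V_\pm^*\cN\subseteq\widehat S\subseteq\cN$.

Put $\zeta(z)=R(z)Wv=R(z)(b_1+b_2)v$. For an admissible triple with
$\im z>0$, Lemma \ref{lem:fact}$.2^o$ gives
\[
(1-V_+)\zeta(z)\in\cN,\qquad(1-V_-)\zeta(\bar z)\in\cN .
\]
Suppose that the spectral measure vanishes on an open subinterval $J'$ of a
regular interval. Then $\zeta$ is analytic across $J'$, so for $x'\in J'$
both vectors $(1-V_\pm)\zeta(x')$ lie in $\cN$. Subtracting them and
applying $p_2$, we find that $(r_1-r_1^*)p_1\zeta(x')\in\cN_1$. We have
$r_1\neq r_1^*$, because $\im F>0$ and $a_1$ is not scalar. Hence
$p_1\zeta(x')\in S_1$. Next,
\[
p_1\zeta(x')-r_2p_2\zeta(x')=p_1(1-V_+)\zeta(x')\in\cN_2,
\]
and since $r_2\neq0$ this forces $p_2\zeta(x')\in S_2$. So
$\zeta(x')\in\widehat S$ on $J'$. By analytic continuation
$\zeta(z)\in\widehat S$ for all $z\in\bC^+$, and therefore
\[
Wv=\lim_{z\to\ii\infty}z\zeta(z)\in\widehat S .
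\]

Now $qp_2b_1v=Wv-b_2v-qp_1b_1v$ lies in $\cN_2$, because $p_1b_1v\in S_1$.
Its image under $\iota_2^*$ is $q\otimes p_2b_1v$, so $p_2b_1v\in S_2$. Thus
there is $b\in b_1+\spn\{1,a_1\}$ with $p_2bv=0$. For this $b$ we have
$b\,\iota_1^*v=1\otimes bv$. With $\phi=(c+c'a_1)^{-1}$ as in Lemma
\ref{lem:eig}, it follows that $b\phi$ is a scalar. Multiplying on the right
by $c+c'a_1$ gives $b\in\spn\{1,a_1\}$. This contradicts (\ref{eq:nondeg}).
\hfill$\square$

\begin{corollary}\label{cor:dich}
Let $C\subseteq qDq$ be a $C^*$-algebra containing $q,Z,W$, and let $\pi$ be
a unital representation of $C$ on a space $K$. Suppose that the spectrum of
$\pi(Z)$ misses an open subinterval of a regular interval. Then this
spectrum is contained in $\Sigma$. In any model which contains $\pi$, the
space $K$ is spanned by common eigenvectors of $a_1$ and $a_2$.
\end{corollary}

\noindent{\bf Proof.}
Let $x$ be in the spectrum of $\pi(Z)$. Take a state of $\pi(C)$ which
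vanishes on $(Z-x)^2$, view it as a state of $C$, and extend it to a state
of $\cT$. Its GNS vector $v$ satisfies $qv=v$ and $Zv=xv$. The spectral
measure at $Wv$ is carried by the spectrum of $\pi(Z)$. So $\dim S=1$ by
Proposition \ref{prop:spread}, and $x\in\Sigma$ by Lemma \ref{lem:eig}.

Since $\Sigma$ is finite, $K$ is spanned by eigenvectors of $Z$. The same
two results apply to each of them.
\hfill$\square$

\section{The unitary group of \boldmath{$Z$}}

In this section the model is $H$, and the admissible triples are the ones
given by the subordination functions near $J$. We denote by
$E:qMq\to W^*(Z)$ the trace-preserving conditional expectation.

\begin{definition}\label{def:L}
For $K\in C_c^\infty(J,B(H))$, write $K(x)=\int\hat K(s)e^{\ii sx}ds$ and
put
\[
K[Z]=\int\hat K(s)u_s\,ds .
\]
Call $K$ a {\em smooth symbol} if there are $K_\pm\in C_c^\infty(J,B(H))$
with
\[
K(x)=K_+(x)(1-V_+(x))=K_-(x)(1-V_-(x)).
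\]
Let $\cL$ be the norm closure of the set of all $K[Z]$ with $K$ a smooth
symbol. It is a left ideal of $B(H)$, and it is invariant under right
multiplication by continuous functions of $Z$. Let $\cM$ be the norm closure
of $\cL+\cL^*$. Finally, for $\Theta\in B(H)$ put
\[
\Av_{m,r}(\Theta)=\frac1m\sum_{j=1}^mu_{jr}\Theta u_{jr}^* .
\]
\end{definition}

\begin{lemma}\label{lem:smooth}
Let $\Gamma,\Gamma'\in\cL$ and $\Theta\in\cM$.

$1^o$ $\|\Gamma u_s\Gamma'^*\|\to0$ as $|s|\to\infty$.

$2^o$ For every $\eps>0$ there is $C$ such that, for all continuous $f$,
\[
\|\Gamma f(Z)\Gamma^*\|\leq\eps\|f\|_\infty+C\|f(Z)\|_2 .
\]

$3^o$ $\lim_{m\to\infty}\limsup_{r\to\infty}\|\Av_{m,r}(\Theta)\|=0$.
\end{lemma}

\noindent{\bf Proof.}
For $K,K'\in C_c^\infty(J,B(H))$ put
\[
I_\eps^\pm(K,K')=\int K(x)R(x\pm\ii\eps)K'(x)^*dx .
\]
Writing the resolvent as a Laplace transform of $u_s$, we get
\[
I_\eps^\pm(K,K')=\mp2\pi\ii\iint_{\pm(s'-s)>0}
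e^{-\eps|s-s'|}\hat K(s)u_{s-s'}\hat K'(s')^*\,ds\,ds' .
\]
So $\|I_\eps^\pm(K,K')\|\leq2\pi\|\hat K\|_1\|\hat K'\|_1$, and
$(I_\eps^--I_\eps^+)/2\pi\ii\to K[Z]K'[Z]^*$ as $\eps\to0$.

Now let $K,K'$ be smooth symbols, and let $f$ be smooth. Because of the
uniform bound, the limit of $I_\eps^+(fK,K')$ does not change if we replace
$K$ by $K_+(x)(1-V_+(x+\ii\eps))$ and $K'$ by $K_-'(x)(1-V_-(x+\ii\eps))$.
By Lemma \ref{lem:fact}$.2^o$ this limit is $\int fK_+\cG K_-'^*dx$.
Treating $I_\eps^-$ in the same way, we obtain
\[
K[Z]f(Z)K'[Z]^*=\frac1{2\pi\ii}\int f(x)
\bigl(K_-\cG^*K_+'^*-K_+\cG K_-'^*\bigr)(x)\,dx .
\]
The bracket is smooth and compactly supported in $J$, where $Z$ has a
positive density. This gives $1^o$ and $2^o$ for such operators, and the
general case follows by approximation.

For $3^o$ we may assume that $\Theta\in\cL$. Writing the sum as a row times
a column, we get
\[
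\|\Av_{m,r}(\Theta)\|^2\leq
\frac1m\bigl\|[\Theta u_{(l-j)r}\Theta^*]_{j,l=1}^m\bigr\| .
\]
By $1^o$, the right-hand side tends to $\|\Theta\|^2/m$ as $r\to\infty$.
\hfill$\square$

\medskip

Let $D_0$ denote the algebra generated by $B_1$ and $B_2$, without closure.

\begin{lemma}\label{lem:red}
Let $V=\sum r_ip_i$ and $V^\flat=\sum r_i^\flat p_i$, where
$r_i,r_i^\flat\in B_i$ have trace zero, and put
$\theta_i=\tau(r_i^{\flat*}r_i)$. Write $\equiv$ for congruence modulo
$\cT(1-V)+(1-V^\flat)^*\cT$. Let $y\in D_0$.

$1^o$ If $1+\theta_1\neq0$, then $y$ is congruent to a scalar.

$2^o$ If $\theta_1\theta_2\neq1$, then $y\equiv0$.

\noindent
The scalar and the coefficients in these congruences can be chosen to depend
smoothly on $r_i$ and $r_i^\flat$.
\end{lemma}

\noindent{\bf Proof.}
By a {\em word} we mean $p_1$, $p_2$, or a product $c_1\cdots c_mp_{i_m}$,
where $c_j\in B_{i_j}$ has trace zero and consecutive indices $i_j$ are
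different. Modulo the left ideal $\cT(1-V)$ we can replace $p_{i'}$ by
$r_ip_i$. Hence, modulo this ideal, the span of the words is invariant under
left multiplication by $B_1$ and $B_2$. As $1=p_1+p_2$, it follows that $y$
is congruent to a linear combination of words.

For a word with $m\geq1$, (\ref{eq:model}) gives
\[
c_1\cdots c_mp_{i_m}\equiv V^{\flat*}c_1\cdots c_mp_{i_m}
=\tau(r_{i_1}^{\flat*}c_1)\,c_2\cdots c_mp_{i_m}.
\]
So $y$ is congruent to a combination of $p_1$ and $p_2$. In particular
$p_{i'}\equiv r_ip_i\equiv\theta_ip_i$. Thus $y$ is congruent to a multiple
of $p_1$, and
\[
1\equiv(1+\theta_1)p_1,\qquad(1-\theta_1\theta_2)p_1\equiv0 .
\]
Both statements follow. Every step is given by a polynomial formula in $r_i$
and $r_i^{\flat*}$, apart from the final division by $1+\theta_1$ or
$1-\theta_1\theta_2$.
\hfill$\square$

\begin{proposition}\label{prop:local}
For $y\in qDq$, the function $E(y)$ is continuous on $J$. For
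$g,g'\in C_c^\infty(J)$ we have
\[
g'(Z)\,y\,g(Z)-g'(Z)g(Z)E(y)\in\cM .
\]
If $y\in qD_0q$, then this difference lies in $\cL+\cL^*$.
\end{proposition}

\noindent{\bf Proof.}
By density it suffices to consider $y\in qD_0q$. Let $\sigma,\sigma'$ be
signs. We apply Lemma \ref{lem:red} with $V=V_\sigma(z)$ and
$V^\flat=V_{\sigma'}(z')$. By (\ref{eq:J}), part $2^o$ of that lemma applies
when $\sigma\neq\sigma'$. Part $1^o$ applies when $\sigma=\sigma'$, and
gives $y\equiv\psi_\sigma(z',z)$ for a smooth scalar function $\psi_\sigma$.

{\em Step 1: the values of $\psi_\pm$ on the diagonal.} Let $x\in J$,
$z=x+\ii\eps$ and $\xi=R(z)\Omega$. Since $V_-^*\Omega=0$, Lemma
\ref{lem:fact} shows that $(1-V_+)\xi=\cG\Omega$. This vector stays bounded
as $\eps\to0$, while $\|\xi\|^2=-\im\tau(R(z))/\eps\to\infty$. So the
congruence $y\equiv\psi_+(z,z)$ gives
\[
\psi_+(x,x)=\lim_{\eps\to0}\frac{\langle y\xi,\xi\rangle}{\|\xi\|^2}
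=\lim_{\eps\to0}\frac{\tau(y|R(z)|^2)}{\tau(|R(z)|^2)} .
\]
The last step uses traciality. The vector $R(\bar z)\Omega$ gives the same
formula for $\psi_-(x,x)$. The last quotient is a ratio of Poisson
integrals, and it tends to $E(y)(x)$ for almost every $x\in J$. Hence $E(y)$
has the smooth version $\psi_+(x,x)=\psi_-(x,x)$ on $J$.

{\em Step 2: a decomposition of symbols.} Take $z=x$ and $z'=x'$ in $J$. By
Lemma \ref{lem:fact}$.3^o$,
\[
x-x'\equiv(xq-Z)-(x'q-Z)^*\equiv0 .
\]
Therefore $\psi_\sigma(x',x)\equiv\psi_\sigma(x,x)$. So for all four choices
of signs there are smooth functions $K_{\sigma\sigma'}$ and
$K'_{\sigma\sigma'}$ on $J\times J$ with
\[
y-E(y)(x)=K_{\sigma\sigma'}\,(1-V_\sigma(x))
+(1-V_{\sigma'}(x'))^*K'_{\sigma\sigma'} .
\]
Put
\[
\Gamma_\sigma=(1-V_\sigma)\Pi_\sigma
=(1-V_\sigma)q-(1-V_\sigma)\Pi_{-\sigma}.
\]
By Lemma \ref{lem:fact}$.3^o$, the first expression is a left multiple of
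$1-V_{-\sigma}$, and the second is a left multiple of $1-V_\sigma$. We
multiply the preceding identity by $\Pi_{\sigma'}(x')^*$ on the left and by
$\Pi_\sigma(x)$ on the right, and sum over the signs. This gives
\begin{equation}\label{eq:symbol}
y-E(y)(x)q=\sum_\sigma\Bigl(L_\sigma(x',x)\Gamma_\sigma(x)
+\Gamma_\sigma(x')^*L'_\sigma(x',x)\Bigr),
\end{equation}
with $L_\sigma$ and $L'_\sigma$ smooth.

{\em Step 3: passing to operators.} Multiply (\ref{eq:symbol}) by
$g'(x')g(x)$, and apply the map
\[
K\mapsto\iint u_{s'}\hat K(s',s)u_s\,ds'\,ds ,
\]
where $\hat K$ is the Fourier transform in both variables. The left-hand
side becomes the difference in the statement. The term containing
$L_\sigma\Gamma_\sigma$ becomes a norm convergent integral
$\int u_{s'}K^{s'}[Z]\,ds'$, in which every $K^{s'}$ is a smooth symbol. So
this term lies in $\cL$. The remaining terms lie in $\cL^*$, by the same
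argument applied to their adjoints.
\hfill$\square$

\begin{notation}\label{not:kappa}
Fix nonzero real functions $g,g'\in C_c^\infty(J)$ with disjoint supports.
Fix $\chi\in C_c^\infty(J)$ with $0\leq\chi\leq1$ and $\chi=1$ on both
supports. We write $\chi$ also for $\chi(Z)$. Put
\[
y_0=g'(Z)Wg(Z)+g(Z)Wg'(Z)\in A,\qquad
\kappa(y)=E\bigl(y_0E(y)y_0\bigr)\quad(y\in qMq).
\]
Proposition \ref{prop:local} gives $y_0\in\cL+\cL^*$. Since
$y_0=y_0^*=\chi y_0\chi$, we can write
\[
y_0=\Gamma+\Gamma^*,\qquad\Gamma\in\cL,
\]
where $\Gamma=\chi\Gamma_0\chi$ for some $\Gamma_0\in\cL$. We choose $\chi$
from now on slightly larger, so that also $\Gamma=\chi\Gamma\chi$.
\end{notation}

\begin{lemma}\label{lem:kappa}
$1^o$ $\kappa(q)\neq0$.

$2^o$ For continuous $f$ we have $\Gamma f(Z)\Gamma^*-\kappa(f(Z))\in\cM$.

$3^o$ The values of $\kappa$ are continuous functions of $Z$ supported in
$J$. For every $\eps>0$ there is $C$ such that
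$\|\kappa(y)\|\leq\eps\|y\|+C\|y\|_2$ for all $y\in qMq$.
\end{lemma}

\noindent{\bf Proof.}
$1^o$ Choose $x$ with $g(x)\neq0$, and a model containing a unit vector
$v=qv$ with $Zv=xv$. Since $x\notin\Sigma$, Lemma \ref{lem:eig} and
Proposition \ref{prop:spread} show that $y_0v=g(x)g'(Z)Wv\neq0$. So
$y_0\neq0$, and $\kappa(q)=E(y_0^2)\neq0$.

$2^o$ Since $\cL$ is a left ideal, $y_0f(Z)y_0-\Gamma f(Z)\Gamma^*$ lies in
$\cL+\cL^*$. Proposition \ref{prop:local}, with both cutoffs equal to
$\chi$, gives $y_0f(Z)y_0-\kappa(f(Z))\in\cM$. It also shows that
$\kappa(f(Z))$ is continuous and supported in the support of $\chi$.

$3^o$ The maps $\Av_{m,r}$ fix $\kappa(f(Z))$. So $2^o$ and Lemma
\ref{lem:smooth}$.3^o$ imply that
$\|\kappa(f(Z))\|\leq\|\Gamma f(Z)\Gamma^*\|$. Lemma \ref{lem:smooth}$.2^o$
now gives the estimate for continuous functions of $Z$. For general $y$,
approximate $E(y)$ in $\|\cdot\|_2$ by continuous functions bounded by
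$\|y\|$. By the estimate, their images under $\kappa$ converge in norm, and
the limit is $\kappa(y)$.
\hfill$\square$

\section{Ideals and atoms}

Let $I$ be the closed ideal of $A$ generated by the elements $f(Z)$ with
$f\in C_0(J)$.

\begin{proposition}\label{prop:I}
$1^o$ Every nonzero $f(Z)$ with $f\in C_0(J)$ generates $I$.

$2^o$ $I$ is simple.

$3^o$ If $e\in A'\cap qMq$ is a projection, then $eI=0$ or $(q-e)I=0$. In
particular, the weak closure of $I$ is a {\rm II}$_1$ factor.
\end{proposition}

\noindent{\bf Proof.}
$1^o$ In the quotient of $A$ by the ideal generated by $f(Z)$, the spectrum
of $Z$ misses a subinterval of $J$. By Corollary \ref{cor:dich} it is
contained in $\Sigma$, so it misses all of $J$.

$2^o$ By Proposition \ref{prop:local} and Lemma \ref{lem:smooth}$.3^o$,
\begin{equation}\label{eq:av}
\lim_{m\to\infty}\limsup_{r\to\infty}
\|\Av_{m,r}(\chi y\chi)-\chi^2E(y)\|=0\qquad(y\in qDq).
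\end{equation}
Let $y\in I$ be positive and nonzero. Since $yI\neq0$, part $1^o$ gives
$a\in A$ with $ya\chi\neq0$. Then $\chi^2E(a^*ya)$ is a nonzero element of
$C_0(J)$. By (\ref{eq:av}) it lies in the closed ideal generated by $y$. By
$1^o$, that ideal is $I$.

$3^o$ Since $e$ commutes with $Z$, (\ref{eq:av}) gives
$\tau(e\chi y\chi)=\tau(e\chi^2E(y))$ for all $y\in qDq$. Hence
$\chi^2e=\chi^2E(e)$. In particular $E(e)$ takes only the values $0$ and $1$
on the set $\{\chi\neq0\}$. Since $e$ also commutes with $y_0$,
\[
\kappa(e)=E(ey_0^2)=E(e)\kappa(q).
\]
By Lemma \ref{lem:kappa}, the functions $\kappa(e)$ and $\kappa(q)$ are
continuous, and $\kappa(q)\neq0$. So $E(e)$ is almost everywhere constant on
some subinterval of $\{\chi\neq0\}$. Thus $e$ or $q-e$ annihilates a nonzero
$f(Z)$ with $f\in C_0(J)$, and by $1^o$ it annihilates $I$.

It follows that the weak closure of $I$ is a finite factor. It is infinite
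dimensional, because it contains $C_0(J)$.
\hfill$\square$

\medskip

We next show that a representation which vanishes on $I$ recovers the two
free algebras separately.

\begin{lemma}\label{lem:quot}
Let $\pi$ be a unital representation of $A$ which vanishes on $I$, realized
on a subspace $K$ of a model. Then $K$ is invariant under $B_1$ and $B_2$.
The restrictions of these two algebras to $K$ are finite dimensional, and
they commute with each other.
\end{lemma}

\noindent{\bf Proof.}
By Corollary \ref{cor:dich}, the spectrum of $\pi(Z)$ is contained in
$\Sigma$. Let $(a_1',a_2')\in\cV$ be close to $(a_1,a_2)$, and put
$Z'=q(a_1'+a_2')q$. Condition (\ref{eq:nondeg}) still holds for the new
pair. The spectrum of $\pi(Z')$ is close to $\Sigma$, so it misses a fixed
interval around $x_0$. By Lemma \ref{lem:x0} we may take this interval to be
regular for $(a_1',a_2')$.

Corollary \ref{cor:dich} therefore applies to $Z'$, and shows that $K$ is
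invariant under $a_1'$ and $a_2'$. These pairs span $\cV$, and $q$ acts as
the identity on $K$. So $K$ is invariant under $B_1$ and $B_2$.

We can now repeat the argument with $C=qDq$. This time $(a_1',a_2')$ can be
any selfadjoint pair close to $(a_1,a_2)$, with $a_2'=0$ in case (P). The
restrictions of $a_1'$ and $a_2'$ to $K$ commute. They also have finite
spectra, since their joint eigenvalues are pairs of atoms of total mass at
least $1$. In case (S), bilinearity shows that $B_1|K$ and $B_2|K$ commute.
In case (P), $B_2$ acts on $K$ by scalars.

Finally, in an infinite dimensional unital $C^*$-algebra the selfadjoint
elements with infinite spectrum are dense. Indeed, an element with finite
spectrum has a spectral projection whose corner is infinite dimensional, and
it can be perturbed inside that corner. So both algebras $B_i|K$ are finite
dimensional.
\hfill$\square$

\begin{lemma}\label{lem:atoms}
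Let $\pi_i$ be an irreducible representation of $B_i$ of finite dimension
$n_i$. Let $w_i$ be the weight of the corresponding matricial atom, with
$w_i=0$ if there is no such atom. Consider the representation
$\pi_1\otimes\pi_2$, in which $B_1$ and $B_2$ commute, and put
\[
\vartheta=w_1/n_1^2+w_2/n_2^2 .
\]

$1^o$ $\pi_1\otimes\pi_2$ occurs in some model if and only if
$\vartheta\geq1$.

$2^o$ It occurs in $H$ if and only if $\vartheta>1$.
\end{lemma}

\noindent{\bf Proof.}
Suppose that $\pi_1\otimes\pi_2$ occurs on a subspace $K$ of a model.
Consider a copy of $\pi_i$ in $K$, with an orthonormal basis
$v_1,\dots,v_{n_i}$. If $w_i=0$, then $\iota_i^*$ vanishes on this copy.
Otherwise let $e_{jl}$ be the corresponding matrix units of the atom. Then
$\iota_i^*v_j=e_{j1}\iota_i^*v_1$, so
\[
p_iv_j=(\langle\,\cdot\,,e_{1j}\rangle\otimes\mathrm{id})\iota_i^*v_1 .
\]
The vectors $e_{1j}$ are orthogonal, with $\|e_{1j}\|_2^2=w_i/n_i$. In
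either case Bessel's inequality gives $\sum_j\|p_iv_j\|^2\leq w_i/n_i$.
Taking the trace of the compression of $p_1+p_2=1$ to $K$, we get
\[
n_1n_2\leq n_2w_1/n_1+n_1w_2/n_2,
\]
that is, $\vartheta\geq1$.

Now assume that $\vartheta\geq1$. Then both weights are positive, since
$B_i\neq\bC$. Also one of the $n_i$ equals $1$, and by symmetry we may take
$n_2=1$. Let $f\in B_2''$ be the unit of the atom $\pi_2$, and let $e_{jl}$
be matrix units for the atom $\pi_1$. Put
\[
T=\sum_je_{1j}(1-f)e_{j1}\in e_{11}Me_{11}.
\]
The summands are free in this corner, and each has the law of the
compression of $1-f$ by a free projection of trace $w_1/n_1$
\cite[Lecture 14]{NS06}. Adding their free cumulants, we see that the law of
$T$ is a dilation of
\[
\bigl(w_2\delta_0+(1-w_2)\delta_1\bigr)^{\boxplus n_1^2/w_1}.
\]
Up to a dilation, this is the law of a projection of trace $1-w_2$
compressed by a free projection of trace $w_1/n_1^2$. By the formula for two
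free projections \cite[Proposition 2.7]{Dy99}, the point $0$ is in its
support when $\vartheta\geq1$, and is an atom exactly when $\vartheta>1$.

A nonzero vector $\xi\in e_{11}H$ lies in $\ker T$ if and only if the
vectors $e_{j1}\xi$ span a copy of $\pi_1\otimes\pi_2$. This proves $2^o$.
When $\vartheta=1$, approximate kernel vectors give such a copy in a Hilbert
space ultrapower of $H$, which is a model.
\hfill$\square$

\medskip

\noindent{\bf Proof of Theorem \ref{thm:main}, parts $1^o$ and $2^o$.}
Lemma \ref{lem:quot}, applied to a faithful representation of $A/I$, shows
that $A/I$ is finite dimensional. Together with Proposition \ref{prop:I},
this proves $1^o$.

By Lemma \ref{lem:quot}, every irreducible representation of $A/I$ is
contained in the restriction to $A$ of some $\pi_1\otimes\pi_2$ which occurs
in a model and satisfies $\pi_2(q)=1$. In case (P) this forces $n_2=1$ and
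$w_2=1/t$. Conversely, such a representation vanishes on $I$, because $I$ is
simple and infinite dimensional. So Lemma \ref{lem:atoms}$.1^o$ shows that
$A\neq I$ if and only if $\alpha\geq1$.

The finite dimensional summand of $W^*(\lambda)$ is nonzero exactly when $I$
annihilates a nonzero vector of $qH$. By Lemma \ref{lem:quot} in the model
$H$, and by Lemma \ref{lem:atoms}$.2^o$, this happens if and only if
$\alpha>1$.
\hfill$\square$

\section{Selflessness}

In this section $\alpha<1$, so $A=I$. We work in the corner $D_q=qDq$,
acting on $qH$. We write $1$ for $q$ and $\tau$ for the normalized trace. By
Proposition \ref{prop:I} we have $A'\cap qMq=\bC1$. Our goal is the
following statement.

\begin{theorem}\label{thm:T}
For every finite set $\mathcal F\subset D_q$ and every $\eps>0$ there is
$T\in B(qH)$ such that $T+T^*\in A$ and $\|T^*yT-\tau(y)1\|<\eps$ for all
$y\in\mathcal F$.
\end{theorem}

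We first prove a version in which $\kappa$ takes the place of $\tau$.

\begin{lemma}\label{lem:copies}
Let $\mathcal F\subset D_q$ be finite, $n\geq1$ and $\eps>0$. There are
operators $T_{jl}\in B(qH)$, $1\leq j,l\leq n$, such that
$T_{jl}+T_{lj}^*\in A$ and
\[
\|T_{jl}^*yT_{j'l'}-\delta_{jj'}\delta_{ll'}\kappa(y)\|<\eps
\qquad(y\in\mathcal F).
\]
\end{lemma}

\noindent{\bf Proof.}
For $1\leq d\leq n^2$ put
\[
T_d=m^{-1/2}\sum_su_s\Gamma^*u_s^*,
\]
where $s$ runs through the numbers $(dm+j)r$ with $1\leq j\leq m$. Then
$T_d+T_d^*=m^{-1/2}\sum_su_sy_0u_s^*\in A$.

Let $y\in\mathcal F$. By Proposition \ref{prop:local} we can write
$\chi y\chi=f(Z)+\Theta$, with $f(Z)=\chi^2E(y)$ and $\Theta\in\cM$. Since
$\Gamma=\Gamma\chi$,
\[
\Gamma u_s^*yu_{s'}\Gamma^*=\Gamma f(Z)u_{s'-s}\Gamma^*
+\Gamma u_s^*\Theta u_{s'}\Gamma^* .
\]
Let $r\to\infty$ with $m$ fixed. By Lemma \ref{lem:smooth}$.1^o$, the last
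term tends to $0$, and so does the first one when $s\neq s'$. So
$T_d^*yT_{d'}\to0$ for $d\neq d'$. Up to an error which tends to $0$, the
operator $T_d^*yT_d$ is the conjugate by $u_{dmr}$ of
$\Av_{m,r}(\Gamma f(Z)\Gamma^*)$.

Now $\kappa(f(Z))=\kappa(y)$. So Lemmas \ref{lem:kappa}$.2^o$ and
\ref{lem:smooth}$.3^o$ show that, for $m$ large and then $r$ large, all the
$T_d^*yT_{d'}$ are as close as we wish to $\delta_{dd'}\kappa(y)$.

Use $n$ of the operators $T_d$ as the $T_{jj}$. For each pair $j<l$ use two
further ones, $T_d$ and $T_{d'}$, and put
\[
T_{jl}=(T_d+\ii T_{d'})/\sqrt2,\qquad
T_{lj}=(T_d-\ii T_{d'})/\sqrt2 .\eqno\square
\]

\medskip

\noindent{\bf Proof of Theorem \ref{thm:T}.}
Let $c_1,\dots,c_n\in A$, and apply Lemma \ref{lem:copies} to the set of all
$c_j^*yc_{j'}$ with $y\in\mathcal F$. The operator
$T=\sum_{j,l}c_jT_{jl}c_l^*$ satisfies $T+T^*\in A$, and $T^*yT$ can be made
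arbitrarily close to
\begin{equation}\label{eq:cov}
\sum_lc_l\,\kappa\Bigl(\sum_jc_j^*yc_j\Bigr)c_l^* .
\end{equation}
So it suffices to choose the $c_j$ in such a way that (\ref{eq:cov}) is
close to $\tau(y)1$.

Since $A$ is simple and $\kappa(1)\neq0$, there are $d_0=1$ and
$d_1,\dots,d_L\in A$ with $\sum_ld_l\kappa(1)d_l^*\geq1$. Put
\[
e=\sum_ld_l^*d_l\geq1,\qquad h_0=\sum_ld_l\kappa(e)d_l^*\geq1 .
\]
Let $\delta>0$. We claim that there are unitaries $v_1,\dots,v_N\in A$ such
that the maps
\[
\Psi(y)=\frac1N\sum_jv_j^*yv_j,\qquad\Psi^*(y)=\frac1N\sum_jv_jyv_j^*
\]
satisfy $\|\Psi(y)-\tau(y)\|_2<\delta$ for $y\in\mathcal F$, and
$\|\Psi^*(h_0)-\tau(h_0)\|_2<\delta$.

Consider the $\|\cdot\|_2$-closed convex hull of the conjugates of a finite
tuple by the unitaries of $A$. Its element of least norm is invariant, and
hence scalar, because $A'\cap qMq=\bC1$. So each of the two requirements can
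be met separately, say by unitaries $v'_j$ and by unitaries $v''_l$. The
products $v_j'v_l''$ meet both, which proves the claim.

Put $h=\Psi^*(h_0)$, so that $1\leq h\leq\|h_0\|$ and
$\|h^{-1/2}-\tau(h_0)^{-1/2}\|_2<\delta$. As our family of elements $c$ we
take
\[
c_{jl}=\tau(h_0)^{1/4}N^{-1/2}h^{-1/2}v_jd_l .
\]
For $y\in\mathcal F$ we have
\[
\sum_{j,l}c_{jl}^*yc_{jl}
=\tau(h_0)^{1/2}\sum_ld_l^*\Psi(h^{-1/2}yh^{-1/2})d_l .
\]
This element is bounded independently of $\delta$. It is within $O(\delta)$
of $\tau(y)\tau(h_0)^{-1/2}e$ in $\|\cdot\|_2$. By Lemma
\ref{lem:kappa}$.3^o$, its image under $\kappa$ tends in operator norm to
$\tau(y)\tau(h_0)^{-1/2}\kappa(e)$ as $\delta\to0$. Finally,
\[
\Bigl\|\sum_{j,l}c_{jl}c_{jl}^*\Bigr\|
\leq\tau(h_0)^{1/2}\Bigl\|\sum_ld_ld_l^*\Bigr\|,\qquad
\sum_{j,l}c_{jl}\kappa(e)c_{jl}^*=\tau(h_0)^{1/2}1 .
\]
Hence (\ref{eq:cov}) tends to $\tau(y)1$ as $\delta\to0$.
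\hfill$\square$

\medskip

\noindent{\bf Proof of Theorem \ref{thm:main}, part $3^o$.}
We follow Ozawa's argument \cite[Section 5]{Oz25}. Let $\mathcal U$ be a
free ultrafilter on $\mathbb N$. Since $D_q$ is separable, Theorem
\ref{thm:T} gives $T\in B(qH)^{\mathcal U}$ with
\[
T+T^*\in A^{\mathcal U},\qquad T^*yT=\tau(y)1\quad(y\in D_q).
\]
The universal $C^*$-algebra for the second relation is the reduced free
product of $(D_q,\tau)$ with the Toeplitz algebra in its vacuum state
\cite[Theorem 4.6.6 and Example 4.6.11]{BO08}. Let $s$ be a standard
semicircular element. By restriction we obtain a homomorphism
\[
D_q*C^*(s)\to D_q^{\mathcal U}
\]
which is the diagonal embedding on $D_q$ and sends $s$ to $T+T^*$.

This reduced free product is simple and has a unique tracial state, because
$C^*(s)$ is abelian with a diffuse trace \cite[Theorem 2]{Dy99}. So the
homomorphism is injective and trace-preserving. It maps $A*C^*(s)$ into
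$A^{\mathcal U}$. By \cite[Theorem 2.6]{Ro25}, the existence of such an
embedding is equivalent to the selflessness of $A$.
\hfill$\square$

\begin{remark}
The same embedding shows that every $C^*$-algebra between $A$ and $qDq$ is
selfless. Inclusions of this kind are studied in \cite{HKPR25}.
\end{remark}

\section{Free Brownian motion, infinite divisibility and the
transformations \boldmath{$\bB_t$}}

\noindent{\bf Proof of Corollary \ref{cor:main}.}
$1^o$ Write $\nu\boxplus\gamma_t=(\nu\boxplus\gamma_{t/2})\boxplus\gamma_{t/2}$.
Neither of the two terms is supported on a line. We have
$\alpha(\gamma_{t/2})=0$, since $W^*(\gamma_{t/2})$ is diffuse. We have
$\alpha(\nu\boxplus\gamma_{t/2})<1$, since the value $1$ is attained only by
point masses. Now apply Theorem \ref{thm:main} in case (S).

\smallskip

$2^o$ Write $\lambda=\mu^{\boxplus3}$ with $\mu\in\cD_c(k)$. The free
cumulants of $\mu$ are cyclically invariant, so $\mu$ is tracial, and we are
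in case (P). By Lemmas \ref{lem:quot} and \ref{lem:atoms}, every irreducible
representation of $A/I$ comes from a matricial atom of $\mu$ with
$w/n^2\geq2/3$. There is at most one such atom, and it has $n=1$. So either
$A=I$ is selfless, or $A/I=\bC$. In the second case the character is unique,
because every character vanishes on $I$.

\smallskip

$3^o$ The hypothesis says that $\alpha(\mu)+1/(1+t)<1$. So
$C^*(\mu^{\boxplus(1+t)})$ is selfless. Let $Y_1,\dots,Y_k$ be its
generators in the GNS representation, with cyclic vector $\xi$, and let $P$
be the projection onto $\bC\xi$. The Boolean cumulants of
$\mu^{\boxplus(1+t)}$ are the numbers
\[
\langle Y_{j_1}P^\perp Y_{j_2}P^\perp\cdots P^\perp Y_{j_n}\xi,\xi\rangle .
\]
Put $c=1/(1+t)$ and $U=P^\perp+\sqrt c\,P$. Replacing $Y_j$ by $UY_jU$
multiplies every Boolean cumulant by $c$, and $\xi$ remains cyclic. So the
operators $UY_jU$ give the GNS representation of $\bB_t(\mu)$.

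Each $UY_jU-Y_j$ has finite rank, so the two $C^*$-algebras have the same
image in the Calkin algebra. That image is isomorphic to
$C^*(\mu^{\boxplus(1+t)})$, since this algebra is unital, simple and
infinite dimensional.
\hfill$\square$

\end{document}
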